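\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}

\title{\bf Symplectic volumes of moduli spaces of\\ Margulis spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Margulis spacetimes are the complete flat Lorentzian $3$-manifolds with non-abelian free fundamental group. Fix the topology of the associated oriented hyperbolic surface, its boundary lengths $L_i>0$ and the Margulis invariants $a_i>0$ of the boundary curves. We prove that the resulting moduli space has finite symplectic volume, equal to a homogeneous rational polynomial in the products $a_iL_i$. We compute these polynomials for every genus and number of boundaries, and show that their generating function is a KP tau function. The same polynomials give the volumes of moduli spaces of complete anti-de Sitter $3$-manifolds defined by two bordered surfaces. As a consequence we obtain the exact mean number of length-contracting isotopy classes of homeomorphisms between two Weil--Petersson random surfaces.
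\end{abstract}

\tableofcontents

\section{Introduction}

Spaces of surface group representations carry natural symplectic forms \cite{AB,Gol}, and in two classical cases their volumes are known exactly. For compact Lie groups they are given by Witten's formulas \cite{Wit2}. For hyperbolic structures one first divides by the mapping class group, and Mirzakhani showed that the volume is then a polynomial in the boundary lengths, governed by the KdV hierarchy \cite{Mir1,Mir2}.

The isometry groups of three-dimensional Lorentzian geometry are the next candidates, since their representation spaces are the phase spaces of $(2+1)$-dimensional gravity \cite{Wit1}. Globally hyperbolic flat and anti-de Sitter spacetimes are parametrized by the tangent bundle and the square of Teichm\"uller space \cite{Mess}, and both have infinite volume modulo mapping classes. Geodesic completeness selects a different family. Its flat members are the spacetimes discovered by Margulis \cite{Mar}. Goldman, Labourie and Margulis characterized their holonomies \cite{GLM}, and Danciger, Gu\'eritaud and Kassel parametrized those with a given linear part \cite{DGK}. Charette and Goldman proved a McShane identity for them \cite{CG}, which is the first step of Mirzakhani's method.

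The volume theory has been missing. To our knowledge, even finiteness has not been established for any such moduli space of positive dimension. One obstacle is that completeness involves all closed curves at once, so it cannot be tested on the pieces of a cut surface. In this paper we determine the volumes for all compact oriented surfaces with boundary, in both flat and anti-de Sitter geometry.

\subsection{Main results}

Let $S$ be a compact oriented surface of genus $g$ with $n\geq1$ labeled boundaries, and assume that
\[
D:=6g-6+2n>0 .
\]
Let $\T$ be the Teichm\"uller space of hyperbolic metrics on $S$ with geodesic boundary. For $\bL\in\R_{>0}^n$, the locus $\T(\bL)$ with boundary lengths $\bL$ has dimension $D$. It carries the Weil--Petersson form, which in Fenchel--Nielsen coordinates is $\omega_\WP=\sum_j\dd\ell_j\wedge\dd\tau_j$. We write $\Mod$ for the group of mapping classes preserving each boundary. Volumes of quotients by $\Mod$ are taken in the orbifold sense.

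A vector $u\in T_Y\T$ defines an affine action of $\pi_1(S)$ on Minkowski space, whose linear part is the holonomy of $Y$. The \emph{Margulis invariant} of a closed curve $\gamma$ is $\dd\ell_\gamma(u)$ \cite{GM}. By \cite{GLM}, the action is proper if and only if $u$ or $-u$ is \emph{admissible}, meaning that $\inf_\gamma \dd\ell_\gamma(u)/\ell_\gamma(Y)>0$. For $\ba\in\R_{>0}^n$, the marked Margulis spacetimes with boundary data $(\bL,\ba)$ therefore form the $2D$-dimensional manifold
\[
\mathcal A(\bL,\ba)=\{(Y,u): Y\in\T(\bL),\ u\text{ admissible},\ \dd L_i(u)=a_i\text{ for all }i\}.
\]
Its symplectic form is the derivative of $\omega_\WP$ along $u$,
\[
\Omega=\sum_j\bigl(\dd\dot\ell_j\wedge\dd\tau_j+\dd\ell_j\wedge\dd\dot\tau_j\bigr),
\]
where $\dot\ell_j,\dot\tau_j$ are the components of $u$. We denote by $W_{g,n}(\bL,\ba)$ the volume of $\mathcal A(\bL,\ba)/\Mod$ for the Liouville measure $\Omega^D/D!$.

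\paragraph{Polytope decomposition.}
An ideal triangulation $\Delta$ of $S$ consists of $E=D+n$ arcs. They are the edges of a dual trivalent ribbon graph with $n$ labeled faces. For $x\in\R^\Delta$, let $\per_i(x)$ be the sum of $x$ along the $i$th face, and define a measure $\mu_\Delta$ on the level sets of $\per=(\per_i)_i$ by
\begin{equation}\label{eq:mu}
\mu_\Delta\prod_i\dd\per_i=2^{2g-2+n}\prod_{\alpha\in\Delta}\dd x_\alpha .
\end{equation}
We use two bounded convex polytopes of dimension $D$:
\begin{align*}
K_\Delta(\ba)&=\{w\in\R_{>0}^\Delta:\per(w)=\ba\},\\
P_\Delta(\bL)&=\{\psi\in\R^\Delta:\per(\psi)=\bL,\ \psi\text{ has positive sum along each closed non-backtracking walk}\}.
\end{align*}

\begin{theorem}\label{thm:polytope}
An open subset of full measure in $\mathcal A(\bL,\ba)$ is $\Mod$-equivariantly diffeomorphic to
\[
\bigsqcup_\Delta P_\Delta(\bL)\times K_\Delta(\ba),
\]
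in such a way that the Liouville measure becomes $\mu_\Delta\otimes\mu_\Delta$. In particular $W_{g,n}(\bL,\ba)<\infty$.
\end{theorem}

The volume of a single cell is only piecewise polynomial, and it depends on $\bL$ and $\ba$ separately. The sum over cells is much simpler.

\begin{theorem}\label{thm:poly}
There is a symmetric homogeneous polynomial $F_{g,n}$ of degree $6g-6+2n$, with non-negative rational coefficients, such that for all $\bL,\ba\in\R_{>0}^n$,
\[
W_{g,n}(\bL,\ba)=F_{g,n}(a_1L_1,\ldots,a_nL_n).
\]
\end{theorem}

\paragraph{Generating function.}
Set $F_{0,3}=1$, and define coefficients $B_g(\mathbf m)$ and a transform $\hat F_{g,n}$ by
\[
F_{g,n}(\mathbf p)=\sum_{\mathbf m}B_g(\mathbf m)\prod_{i}\frac{p_i^{m_i}}{(m_i!)^2},\qquad
\hat F_{g,n}(\boldsymbol\lambda)=\sum_{\mathbf m}B_g(\mathbf m)\prod_i\lambda_i^{-m_i-1}.
\]
A \emph{loop configuration} $C$ in a trivalent graph is a set, possibly empty, of pairwise disjoint simple cycles. Cycles of length $1$ and $2$ are allowed. We write $\#C$ for the number of cycles and $|C|$ for their total length.

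\begin{theorem}\label{thm:graph}
With $\Gamma$ ranging over connected trivalent ribbon graphs of genus $g$ with $n$ labeled faces,
\begin{equation}\label{eq:graph}
\hat F_{g,n}(\boldsymbol\lambda)=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{C}(-1)^{\#C}\,2^{E-|C|}\prod_{\alpha}\frac1{\lambda_{i(\alpha)}+\lambda_{j(\alpha)}} .
\end{equation}
Here $C$ ranges over the loop configurations of $\Gamma$, and $i(\alpha),j(\alpha)$ are the faces on the two sides of the edge $\alpha$.
\end{theorem}

For example, in type $(1,1)$ there is one graph. It has six automorphisms and three cycles of length $2$, so $B_1(2)=\frac16\cdot\frac{8-3\cdot 2}{8}=\frac1{24}$. The first polynomials are
\[
F_{1,1}=\frac{p_1^2}{96},\qquad F_{0,4}=\frac{(p_1+p_2+p_3+p_4)^2}{2},\qquad F_{1,2}=\frac{(p_1+p_2)^4}{1152},\qquad F_{2,1}=\frac{91}{48}\,\frac{p_1^8}{(8!)^2}.
\]
In general $F_{g,n}$ is not a function of $\sum_i p_i$ alone: one has $B_0(4,0,0,0,0)=12$ and $B_0(2,2,0,0,0)=8$.

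All topologies can be collected in the formal series
\[
\mathcal Z(T_1,T_2,\ldots)=\exp\sum_{\substack{g\geq0,\ n\geq1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}\sum_{\mathbf m}B_g(\mathbf m)\prod_{i=1}^n(m_i+1)T_{m_i+1}.
\]

\begin{theorem}\label{thm:kp}
For $k\geq1$ let
\[
\phi_k(\lambda)=\lambda^{k-1}\sum_{r\geq0}\Bigl(\frac{\hbar}{\lambda^3}\Bigr)^r\sum_{j+m=2r}(-1)^j\binom{k-\frac12}{j}\frac{(j+3m-1)!!}{3^m\,m!}.
\]
For every $N\geq1$, the substitution $T_k=\frac1k\sum_{j=1}^N\lambda_j^{-k}$ gives
\begin{equation}\label{eq:det}
\mathcal Z=\frac{\det\bigl(\phi_k(\lambda_j)\bigr)_{j,k=1}^N}{\prod_{i<j}(\lambda_j-\lambda_i)} .
\end{equation}
Consequently $\mathcal Z$ is a tau function of the KP hierarchy.
\end{theorem}

\paragraph{Anti-de Sitter manifolds.}
Say that $X\in\T$ \emph{dominates} $Y\in\T$ if $\inf_\gamma\ell_\gamma(X)/\ell_\gamma(Y)>1$. The two holonomies act on $\mathrm{AdS}^3=\mathrm{PSL}_2(\R)$ by left and right multiplication. This action is proper exactly when one surface dominates the other \cite{GK}, and the quotient is then a complete anti-de Sitter manifold. If $L_i'>L_i$ for all $i$, let
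\[
\mathcal D(\bL',\bL)=\{(X,Y)\in\T(\bL')\times\T(\bL): X\text{ dominates }Y\}.
\]
Its symplectic form is $\omega_\WP(X)-\omega_\WP(Y)$, whose Liouville measure is the product of the two Weil--Petersson measures.

\begin{theorem}\label{thm:ads}
The volume of $\mathcal D(\bL',\bL)/\Mod$ is
\[
F_{g,n}\Bigl(\frac{L_1'^2-L_1^2}2,\ldots,\frac{L_n'^2-L_n^2}2\Bigr).
\]
\end{theorem}

This has an interpretation in terms of random surfaces. Let $V_{g,n}(\bL)$ be the Weil--Petersson volume of $\T(\bL)/\Mod$.

\begin{corollary}
Let $X$ and $Y$ be independent Weil--Petersson random surfaces of genus $g$, with boundary lengths $L_i'>L_i$ respectively. Count the isotopy classes of orientation- and label-preserving homeomorphisms $X\to Y$ that shorten the lengths of all closed geodesics by at least a common factor greater than $1$. The mean of this number is
\[
\frac{F_{g,n}\bigl(\tfrac12(L_1'^2-L_1^2),\ldots,\tfrac12(L_n'^2-L_n^2)\bigr)}{V_{g,n}(\bL')\,V_{g,n}(\bL)} .
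\]
\end{corollary}
\begin{proof}
After choosing markings, we are counting the $\varphi\in\Mod$ with $(X,\varphi Y)\in\mathcal D(\bL',\bL)$. Unfolding this sum turns the integral over the two moduli spaces into the volume in Theorem~\ref{thm:ads}.
\end{proof}

For one-holed tori the mean is $6(L'^2-L^2)^2/\bigl((L'^2+4\pi^2)(L^2+4\pi^2)\bigr)$.

\subsection{Discussion}

\paragraph{Relation with earlier work.}
The two factors in Theorem~\ref{thm:polytope} are known parametrizations. The first is Luo's polytope model of Teichm\"uller space \cite{Luo}. The second comes from Thurston's strip deformations \cite{Thu}, through the theorem of Danciger, Gu\'eritaud and Kassel \cite{DGK}. What we add is that the two are symplectically dual, with a constant pairing.

The pairing is Kontsevich's $2$-form on metric ribbon graphs \cite{Kon}. Mondello obtained that form as the limit of $\omega_\WP$ for long boundaries \cite{Mon}, whereas here it appears exactly at all boundary lengths. Budd, Meeusen and Zonneveld \cite{BMZ} use the technique of cutting a moduli space into polytopes with constant symplectic form, and evaluating their volumes by inclusion--exclusion, for the genus-$0$ Weil--Petersson measure.

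\paragraph{Comparison with Kontsevich's theorem.}
As in \cite{Kon}, our symplectic forms are sums of curvatures of circle bundles, one for each boundary. Our cells have additional facets, on which the hyperbolic surface degenerates. The main point in Theorems~\ref{thm:poly} and~\ref{thm:ads} is that these facets do not contribute to Stokes' formula. The terms $C=\emptyset$ in \eqref{eq:graph} form Kontsevich's graph sum, and the others couple it to the $O(m)$ loop model \cite{Kos} at $m=-1$. The function $\mathcal Z$ depends on the even times, so it is not a KdV tau function.

\paragraph{Other Lorentzian manifolds.}
We do not treat non-orientable surfaces or parabolic holonomy. In the anti-de Sitter case both representations are assumed to lie in $\T$. This excludes closed anti-de Sitter manifolds, for which a combinatorial parametrization is asked for in \cite[Section~1.4]{DGK}.

\section{Polytope coordinates for Margulis spacetimes}

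We recall the two parametrizations, and then describe what a strip deformation does to a single boundary.

\subsection{Luo's coordinates}

Fix $\Delta$ and $Y\in\T$. Realize each arc $\alpha$ as a geodesic orthogonal to the boundary, of length $\ell_\alpha$. The arcs cut $Y$ into $4g-4+2n$ right-angled hexagons. They cut the boundary into \emph{gaps}, which correspond to the corners of the ribbon graph. Let $y_c$ be the length of the gap $c$.

In a hexagon with gaps $y_1,y_2,y_3$, assign to the arc opposite $y_j$ the number $t_j=\frac12(y_k+y_l-y_j)$, where $\{j,k,l\}=\{1,2,3\}$. Each gap is then the sum of the $t$'s of the two adjacent arcs. Let $\psi_\alpha$ be the sum of the two numbers $t$ that $\alpha$ receives from its two sides. By \cite[Theorem~1.2]{Luo},
\begin{equation}\label{eq:luo}
\psi:\T(\bL)\to P_\Delta(\bL)\quad\text{is a real-analytic diffeomorphism.}
\end{equation}
The formula for $\psi$ is linear in $y$ and makes sense for any vector of gaps. The sum of $\psi$ along a closed non-backtracking walk is the sum of the gaps at the corners it passes. Together with \eqref{eq:luo}, this gives
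\begin{equation}\label{eq:image}
P_\Delta(\bL)=\{\psi(y): y>0,\text{ and the gaps on boundary }i\text{ sum to }L_i\}.
\end{equation}

Put $\kappa_\alpha=\tanh(\ell_\alpha/2)$. The cosine law in a hexagon can be written as
\begin{equation}\label{eq:kappa}
\kappa_j^2=\frac{\cosh t_k\cosh t_l}{\cosh t_j\cosh(t_1+t_2+t_3)},\qquad
1-\kappa_j^2=\frac{\sinh y_k\sinh y_l}{\cosh t_j\cosh(t_1+t_2+t_3)} .
\end{equation}
Thus $\kappa_j$ extends analytically to all real $y$, and equals $1$ when an adjacent gap vanishes. The gaps embed $\T$ as the set of $y>0$ for which the two values of $\kappa$ agree on every arc.

\subsection{Strip deformations}

Let $\mathcal W$ be the space of positively weighted arc systems that cut $S$ into disks. Its top-dimensional cells are the orthants $\R_{>0}^\Delta$. Given $(Y,w)\in\T\times\mathcal W$, attach funnels to $Y$ and cut along the complete geodesic that extends each weighted arc $\alpha$. Insert there a strip bounded by two ultraparallel geodesics, whose narrowest cross-section is at the midpoint of $\alpha$ and has width $w_\alpha/\cosh(\ell_\alpha/2)$. Call the convex core of the result $X(Y,w)$, and put
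\[
u(Y,w)=\partial_r\big|_{r=0}X(Y,rw).
\]
For every $Y$, the following holds by \cite[Theorems~1.5 and~1.8]{DGK}:
\begin{itemize}
\item $w\mapsto u(Y,w)$ is a homeomorphism from $\mathcal W$ onto the open convex cone of admissible vectors;
\item $w\mapsto X(Y,w)$ is a homeomorphism from $\mathcal W$ onto the set of surfaces dominating $Y$.
\end{itemize}
Both maps are continuous in $(Y,w)$ and smooth on each cell up to its faces in $\mathcal W$. In particular $\mathcal W$ is a connected orientable manifold. Its orientation is preserved by $\Mod$, because $u$ is equivariant and $\Mod$ preserves the orientation of $\T$.

An arc of $\Delta$ is \emph{flippable} if it borders two different hexagons. Such an arc can be replaced by exactly one other arc to give a new triangulation. An arc that is not flippable is the only arc ending on some boundary.

\begin{lemma}\label{lem:rank}
For each $i$, let $\Phi_i$ be a function of the weights of the arc ends on boundary $i$, with positive partial derivatives. Let $A$ be $\Delta$, or $\Delta$ minus a flippable arc. Then the Jacobian of $(\Phi_1,\ldots,\Phi_n)$ with respect to $(w_\alpha)_{\alpha\in A}$ has rank $n$.
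\end{lemma}
\begin{proof}
This is clear for $n=1$. Otherwise there are at least four hexagons, so one of them has all three arcs in $A$. The graph with the boundaries as vertices and $A$ as edges is therefore connected and has a closed walk of length $3$. If $\sum_i x_i\,\dd\Phi_i=0$, then $\operatorname{sign}x_i=-\operatorname{sign}x_j$ whenever an arc joins $i$ to $j$. This forces $x=0$.
\end{proof}

Consider a level set of such a map $\Phi$ in $\T(\bL)\times\mathcal W$. By the lemma, it meets each top cell in a manifold of dimension $2D$, and the rest of it lies in countably many manifolds of dimension $2D-1$.

\subsection{Boundary words}

Let
\[
v=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=\frac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \langle\xi,\xi'\rangle=2\tr(\xi\xi').
\]
Identify $\mathrm{PSL}_2(\R)$ with the unit tangent bundle of $\mathbb H^2$, so that right multiplication by $e^{tv}$ is the geodesic flow and right multiplication by $e^{tJ}$ turns left by the angle $t$. The generator $\nu$ of sideways motion to the left is orthogonal to $v$ and $J$.

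Orient a boundary of $Y$, of length $L$, with the surface on its left. Choose a base point and parametrize the boundary at constant speed by $q\in\R/\Z$. List the arc ends $e$ in order, with their positions $q_e$ and the numbers $w_e,\kappa_e$ of their arcs. Abstractly, a \emph{word} of period $k\geq1$ is a sequence $(q_e,w_e,\kappa_e)_{e\in\Z}$ in which $w$ and $\kappa$ are $k$-periodic and
\[
q_e\leq q_{e+1},\qquad q_{e+k}=q_e+1,\qquad w_e\geq0,\qquad 0\leq\kappa_e\leq1,\qquad a:=\sum_{e=1}^kw_e>0 .
\]

The translation that opens the strip at $\alpha$ moves each foot of $\alpha$ along a curve at distance $\ell_\alpha/2$ from its axis. This curve has length $w_\alpha$ and turns left with curvature $\kappa_\alpha$. Put $\xi_e=v+\kappa_eJ$, so that $\langle\xi_e,\xi_e\rangle=1-\kappa_e^2$. The corresponding boundary of $X(Y,w)$ has length $\cL$, where
\[
2\cosh\frac{\cL}2=\tr H,\qquad H=\prod_{e=1}^k e^{w_e\xi_e}\,e^{L(q_{e+1}-q_e)v}.
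\]
For fixed $L>0$ we regard $\cL$ as a function on all words. Since $v$ and $\xi_e$ have non-negative entries, every cyclic rearrangement of this product is entrywise at least $e^{Lv}$. Hence
\begin{equation}\label{eq:trace}
\cL\geq L,\qquad \frac{\partial\tr H}{\partial w_e}\geq\tr(\xi_ee^{Lv})=\sinh\frac L2,
\end{equation}
with equality at $w=0$. In particular $\dd L_i(u(Y,w))=\per_i(w)$.

Call a function or $1$-form on words \emph{consistent} if, for each $k$, it is real-analytic on a neighborhood of the set of words in $\R^{3k}$, and
\begin{enumerate}
\item[(a)] it is invariant under the relabeling $e\mapsto e+1$ and under common translations of the $q_e$;
\item[(b)] its restriction to $\{w_e=0\}$ is its pullback under deletion of the letter $e$;
\item[(c)] its restriction to $\{q_e=q_{e+1},\ \kappa_e=\kappa_{e+1}=1\}$ is its pullback under the map that merges these two letters and adds their weights.
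\end{enumerate}
The functions $a$ and $\cL$ are consistent.

\section{Symplectic structure and measure}

We show that both symplectic forms have primitives that are sums over the boundaries, each term depending only on the boundary word.

\subsection{Surfaces with base points}

Let $\widehat\T\to\T$ be the bundle of surfaces with a base point on each boundary. Parametrize each boundary of $S$ by $q\in\R/\Z$, and use markings that follow the boundary geodesics at constant speed from the base points. Let $\rho$ be the holonomy. Along a lift $b$ of boundary $i$, the unit tangent vectors have the form $U_be^{qL_iv}$.

A tangent vector to $\widehat\T$ is the velocity of a path of such data. A \emph{potential} for it is a smooth map $f:\widetilde S\to\mathfrak{sl}_2(\R)$ with
\begin{equation}\label{eq:potential}
f(\gamma x)=\Ad_{\rho(\gamma)}f(x)+\dot\rho(\gamma)\rho(\gamma)^{-1},\qquad f|_b(q)=\dot U_bU_b^{-1}+q\dot L_i\Ad_{U_b}v .
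\end{equation}
Potentials exist by a partition of unity, and $\dd f$ is the corresponding variation of the flat connection. Set
\[
\widehat\omega(f,f')=\int_S\langle\dd f\wedge\dd f'\rangle .
\]
This is the Atiyah--Bott form on flat connections equal to $L_iv\,\dd q$ on the boundary, modulo gauge transformations that are trivial there \cite{AB,Jef}. It is closed, since it is locally the pullback of a constant form on an affine space of connections.

Suppose that $\varphi$ has the same equivariance as $f$, but is locally constant away from the lifts of some disjoint oriented simple arcs or curves $\alpha$. The form $\langle f-\varphi,\dd f'\rangle$ descends to the complementary pieces of $S$. Stokes' theorem on these pieces gives
\begin{equation}\label{eq:cut}
\widehat\omega(f,f')=\int_{\partial S}\langle f-\varphi,\dd f'\rangle+\sum_\alpha\int_\alpha\langle\varphi_{\rm right}-\varphi_{\rm left},\dd f'\rangle .
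\end{equation}

If $f$ slides the $i$th base point, take $\varphi=0$ to get $\widehat\omega(f,\cdot)=L_i\,\dd L_i$. If $f$ is the twist along a simple closed geodesic $\gamma$, take for $\varphi$ the velocities of the complementary pieces. Then $f=\varphi$ on the boundary, and $\varphi$ jumps by the unit generator of translation along $\gamma$. This gives $\widehat\omega(f,\cdot)=\pm\dd\ell_\gamma$, with a universal sign. Twist vectors span the tangent spaces of $\T(\bL)$. By Wolpert's twist--length duality \cite{Wol}, $\widehat\omega$ therefore restricts to $\pm\omega_\WP$ on each level set $\widehat\T(\bL)$. We choose the direction of twisting so that the sign is $+$.

\subsection{A primitive along strip deformations}

Fix $L>0$ and a word. For $r\in[0,1]$, let $\cL_r$ be the value of $\cL$ when $w$ is replaced by $rw$. Consider paths $h_r:\R\to\mathrm{PSL}_2(\R)$ that satisfy $h_r^{-1}\partial_qh_r=Lv$ between the points $q_e$, and jump at $q_e$ by right multiplication with $e^{rw_e\xi_e}$. Coincident jumps are performed in order. The condition
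\[
h_r(q+1)=e^{\cL_rv}h_r(q)
\]
determines such a path up to left multiplication by $e^{x(r)v}$. We fix $x(r)$ by requiring
\begin{equation}\label{eq:gauge}
h_0(q)=e^{qLv},\qquad \int_0^1\Bigl(\langle\partial_rh_r\,h_r^{-1},v\rangle-q\,\partial_r\cL_r\Bigr)\dd q=0 .
\end{equation}
The integrand is $1$-periodic, and the second condition prescribes $x'(r)$. Let $h_{r,e}$ be the value of $h_r$ halfway through the $e$th jump. Since the holonomy stays hyperbolic, $h_{r,e}$ is analytic in $r$ and in the word. Define a $1$-form on words by
\begin{equation}\label{eq:theta}
\vartheta_r=\sum_{e=1}^kw_e\,\bigl\langle\Ad_{h_{r,e}}\xi_e,\ \dd h_{r,e}\,h_{r,e}^{-1}-q_e\,\dd\cL_r\,v\bigr\rangle .
\end{equation}
At $r=0$ it reduces to
\begin{equation}\label{eq:theta0}
\vartheta_0=L\sum_e w_e\,\dd q_e .
\end{equation}

\begin{lemma}\label{lem:theta}
The form $\vartheta_r$ is consistent. Its value on the generator of translations is $\cL_r\,\partial_r\cL_r$.
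\end{lemma}
\begin{proof}
Translating the word by $\delta$ replaces $h_r(q)$ with $e^{\delta\cL_rv}h_r(q-\delta)$, because the latter again satisfies \eqref{eq:gauge}. Both arguments of the pairing in \eqref{eq:theta} are then conjugated by $e^{\delta\cL_rv}$, so each summand is invariant. The same computation with $\delta=1$ shows that the summands are $k$-periodic in $e$. This proves (a).

It also shows that the value on the generator is $\cL_r\sum_ew_e\langle\Ad_{h_{r,e}}\xi_e,v\rangle$. The terms of this sum are the jumps of the step function $q\mapsto\langle\partial_rh_r\,h_r^{-1},v\rangle$, which increases by $\partial_r\cL_r$ over a period.

Property (b) is immediate. On the locus in (c), the path $h_r$ away from $q_e$ depends only on the merged word, and $\xi_e=\xi_{e+1}=\xi:=v+J$. Both $h_{r,e}$ and $h_{r,e+1}$ have the form $he^{x\xi}$, where $h$ is the value just before the two jumps and $x$ is a function of the word. Since $\langle\xi,\xi\rangle=0$,
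\[
\bigl\langle\Ad_{he^{x\xi}}\xi,\ \dd(he^{x\xi})\,(he^{x\xi})^{-1}\bigr\rangle=\langle\Ad_h\xi,\dd h\,h^{-1}\rangle .
\]
The two summands therefore add up to the summand of the merged letter.
\end{proof}

We use the paths $h_r$ to lift the strip deformation to a map
\[
\widehat X_r:\widehat\T(\bL)\times\R_{>0}^\Delta\to\widehat\T .
\]
Namely, we place the base points on $X(Y,rw)$ so that the unit tangent vectors along the old gaps are $U_bh_r(q)$. A superscript $(i)$ will mean that an object is evaluated on the word of boundary $i$, with $L=L_i$.

\begin{proposition}\label{prop:primitive}
We have $\partial_r\,\widehat X_r^*\widehat\omega=\sum_i\dd\vartheta_r^{(i)}$.
\end{proposition}
\begin{proof}
Let $f$ be a potential for $\partial_r\widehat X_r$. Let $\delta$ be a variation of $(Y,w)$, and let $f'$ be a potential for its image under $\widehat X_r$. By Cartan's formula it suffices to prove that $\widehat\omega(f,f')=\sum_i\vartheta_r^{(i)}(\delta)$.

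Identify $S$ with $Y$, so that the arcs end at the parameters $q_e$. Apply \eqref{eq:cut}, taking $\varphi$ on each lifted hexagon to be its velocity in $\mathbb H^2$ as $r$ increases. Along a boundary lift $b$,
\[
f-\varphi=\Ad_{U_b}\bigl(q\,\partial_r\cL_r\,v-\partial_rh_r\,h_r^{-1}\bigr),\qquad \dd f'=\delta\cL_r\,\Ad_{U_b}v\,\dd q .
\]
The boundary term therefore vanishes by \eqref{eq:gauge}.

Consider a lifted arc $\alpha$ running from the end $e$ to the end $\bar e$. Put $R_e=U_bh_{r,e}$, where $b$ is the boundary lift containing $e$, and define $R_{\bar e}$ likewise. The jump of $\varphi$ from left to right is $\zeta_e=w_e\Ad_{R_e}\xi_e$, and $\zeta_{\bar e}=-\zeta_e$. So $\alpha$ contributes
\[
-\langle\zeta_e,f'(q_e)\rangle-\langle\zeta_{\bar e},f'(q_{\bar e})\rangle .
\]
The frames $R_e$ and $R_{\bar e}$ sit at the ends of a translate of $\alpha$, so $R_{\bar e}=R_ee^{\ell_\alpha\nu}e^{\pi J}$. Since $\nu$ is orthogonal to $\xi_e$, it follows that
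\[
\langle\zeta_e,\delta R_e\,R_e^{-1}\rangle+\langle\zeta_{\bar e},\delta R_{\bar e}\,R_{\bar e}^{-1}\rangle=0 .
\]
Adding this identity splits the contribution of $\alpha$ into the terms $\langle\zeta_e,\delta R_e\,R_e^{-1}-f'(q_e)\rangle$, one for each end. By \eqref{eq:potential}, these are the summands of \eqref{eq:theta}.
\end{proof}

Define two $1$-forms on words,
\[
\theta^{\rm flat}=\frac1a\sum_ew_e\,\dd q_e,\qquad \theta^{\rm AdS}=\frac{2}{\cL^2-L^2}\int_0^1\vartheta_r\,\dd r .
\]
The denominator is positive by \eqref{eq:trace}. By Lemma~\ref{lem:theta}, both forms are \emph{connections}, by which we mean consistent $1$-forms taking the value $1$ on the generator of translations. The differential of a connection, and the difference of two connections, descend to words modulo translation. They thus do not depend on base points.

\begin{corollary}\label{cor:forms}
On $\T(\bL)\times\R_{>0}^\Delta$ we have
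\begin{align}
\Omega&=\sum_ia_iL_i\,\dd\theta^{{\rm flat},(i)} &&\text{on }\{\per(w)=\ba\},\label{eq:flat}\\
\omega_\WP(X)-\omega_\WP(Y)&=\sum_i\tfrac12(L_i'^2-L_i^2)\,\dd\theta^{{\rm AdS},(i)} &&\text{on }\{\cL^{(i)}=L_i'\text{ for all }i\}.\label{eq:ads}
\end{align}
\end{corollary}
\begin{proof}
Integrating Proposition~\ref{prop:primitive} over $r$ gives \eqref{eq:ads}. For \eqref{eq:flat}, note that $\widehat\omega-\sum_j\dd\ell_j\wedge\dd\tau_j$ lies in the ideal generated by the $\dd L_i$. On $\{\per(w)=\ba\}$ we have $\widehat X_r^*\dd L_i=O(r^2)$. Hence $\partial_r|_{r=0}\widehat X_r^*\widehat\omega=\Omega$ there, and we conclude with \eqref{eq:theta0}.
\end{proof}

\subsection{The measure on the polytopes}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
The strip map identifies $\mathcal A(\bL,\ba)$ with the level set $\{\per(w)=\ba\}$ in $\T(\bL)\times\mathcal W$. On a top cell, $w\mapsto u(Y,w)$ is linear and injective, hence a linear isomorphism. With \eqref{eq:luo}, this gives the equivariant diffeomorphism. The remaining cells have measure zero by Lemma~\ref{lem:rank}.

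It remains to compute $\Omega=\sum_i\sum_e\dd w_e\wedge\dd(L_iq_e)$. Let $t_e^-$ be the number $t$ that the arc of $e$ receives from the hexagon preceding $e$ along the boundary. Adding up gaps gives
\[
L_iq_e=x_i+\sum_{1\leq j<e}\psi_j+t_e^-,\qquad 1\leq e\leq k,
\]
where $x_i$ does not depend on $e$. The term $x_i$ drops out of $\Omega$ because $\sum_e\dd w_e=0$. The two ends of an arc $\alpha$ are preceded by its two opposite sides, so $t_e^-+t_{\bar e}^-=\psi_\alpha$. We may therefore replace $t_e^-$ by $\psi_e/2$. Using also $\sum_e\dd\psi_e=0$ on each boundary, we obtain
\[
\Omega=-\frac12\sum_i\sum_{e<j}\bigl(\dd w_e\wedge\dd\psi_j+\dd\psi_e\wedge\dd w_j\bigr).
\]

Kontsevich's form $\frac12\sum_i\sum_{e<j}\dd x_e\wedge\dd x_j$ is symplectic on the level sets of $\per$, and its Liouville measure is $\mu_\Delta$; see \cite[Appendix~C]{Kon} and \cite{CMS}. If $M$ is its matrix in a basis of $\ker(\per)$, then $\Omega$ has matrix $-\bigl(\begin{smallmatrix}0&M\\M&0\end{smallmatrix}\bigr)$. The Pfaffian of this matrix is $\pm\operatorname{Pf}(M)^2$, which gives the measure $\mu_\Delta\otimes\mu_\Delta$. Finally, there are finitely many triangulations modulo $\Mod$, and $P_\Delta(\bL)$ is bounded by \eqref{eq:image}.
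\end{proof}

\section{Polynomiality of the volumes}

In Corollary~\ref{cor:forms}, the two geometries differ only in the connections and in the equations imposed on the weights. We now prove that neither choice affects the integral.

\subsection{Deformation invariance}

A \emph{constraint} is a consistent function $\Phi$ on words with $\partial\Phi/\partial w_e>0$ for all $e$, and with the following property. For each period $k$ there is $\varepsilon_0>0$ such that $\Phi\leq-\varepsilon_0$ when $a\leq\varepsilon_0$, and $\Phi\geq\varepsilon_0$ when $a\geq1/\varepsilon_0$. The functions $a-a_i$ and $\cL-L_i'$, with $L=L_i<L_i'$, are constraints; for the second one this follows from \eqref{eq:trace}.

Choose $\bL$, and for each boundary a constraint $\Phi_i$ and a connection $\theta_i$. Let $Z_\Delta\subset\T(\bL)\times\R_{>0}^\Delta$ be the common zero set of the $\Phi_i$. It is a manifold of dimension $2D$ by Lemma~\ref{lem:rank}. We orient it as a level set, using the Weil--Petersson orientation and a fixed orientation of $\mathcal W$. For $\mathbf p\in\R^n$, put
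\[
I(\mathbf p)=\sum_{\Delta\bmod\Mod}\frac1{|\Aut\Delta|}\int_{Z_\Delta}\frac{\bigl(\sum_ip_i\,\dd\theta_i\bigr)^D}{D!}.
\]

\begin{proposition}\label{prop:invariance}
These integrals converge absolutely. The homogeneous polynomial $I$ does not depend on $\bL$, on the constraints, or on the connections.
\end{proposition}

We use Stokes' theorem for semianalytic sets \cite{Her}, in the following form. Let $\mathcal N$ be a bounded oriented semianalytic submanifold of Euclidean space. Its frontier $\overline{\mathcal N}\setminus\mathcal N$ has smaller dimension, and has a finite stratification compatible with any finite family of semianalytic sets. Forms that are smooth near $\overline{\mathcal N}$ are absolutely integrable on $\mathcal N$ and on the strata. Moreover, $\int_{\mathcal N}\dd\beta$ is a fixed integer combination of the integrals of $\beta$ over the strata of codimension one. Wherever $\overline{\mathcal N}$ is a manifold with boundary, the coefficient is given by the usual boundary orientation.

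\begin{proof}[Proof of Proposition~\ref{prop:invariance}]
Take two sets of data and interpolate them linearly, obtaining $\bL^s,\Phi_i^s,\theta_i^s$ for $s\in[0,1]$. We replace $\Phi^s$ by $\Phi^s-s(1-s)\boldsymbol\varepsilon$, for a small vector $\boldsymbol\varepsilon\in\R^n$. Let
\[
\Sigma_\Delta=\{(s,y):0<s<1,\ y\in\T(\bL^s)\},\qquad \mathcal N_\Delta=\{(s,y,w)\in\Sigma_\Delta\times\R_{>0}^\Delta:\Phi^s=0\}.
\]
By Sard's theorem we can choose $\boldsymbol\varepsilon$ so that $0$ is a regular value of $\Phi^s$ on $\Sigma_\Delta\times\R_{>0}^A$, for every $\Delta$ and every subset $A\subset\Delta$ that meets all boundaries.

The manifold $\mathcal N_\Delta$ has dimension $2D+1$. On it, the total weight at each boundary is bounded above and away from zero. By \eqref{eq:kappa}, the words modulo translation are analytic functions of $(y,w)$ near its closure. So $\mathcal N_\Delta$ is bounded and semianalytic, and the closed form
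\[
\sigma=\sum_ip_i\bigl((1-s)\,\dd\theta_i^0+s\,\dd\theta_i^1+\dd s\wedge(\theta_i^1-\theta_i^0)\bigr)
\]
is smooth near $\overline{\mathcal N}_\Delta$. Apply Stokes' theorem to $\sigma^D$, with a stratification adapted to the coordinate faces, and sum over $\Delta$ with weights $1/|\Aut\Delta|$. We examine the strata of dimension $2D$ in three cases.

\emph{All gaps are positive and $s\in\{0,1\}$.} An arc of weight zero is flippable, since every boundary has positive total weight. By Lemma~\ref{lem:rank}, the part where some weight vanishes has dimension less than $2D$. What remains are the two manifolds $Z_\Delta$, whose integrals converge absolutely. They contribute $D!$ times the difference of the two values of $I(\mathbf p)$.

\emph{All gaps are positive and $0<s<1$.} By the choice of $\boldsymbol\varepsilon$, exactly one weight $w_\alpha$ vanishes, and $\overline{\mathcal N}_\Delta$ is a manifold with boundary there. Let $\Delta'$ be obtained by flipping $\alpha$. By (b), this facet is also a facet of $\mathcal N_{\Delta'}$, and the two restrictions of $\sigma$ agree. The induced orientations are opposite, because the two cells lie on opposite sides of their common face in $\mathcal W$. Flipping is an equivariant involution on pairs $(\Delta,\alpha)$, so these contributions cancel in the weighted sum.

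\emph{Some gap vanishes.} Let $\mathcal S$ be such a stratum, and let $O$ be the set of gaps that vanish on it. We show that $\sigma|_{\mathcal S}$ has a nonzero kernel at every point, so that $\sigma^D|_{\mathcal S}=0$.

Approach a point of $\mathcal S$ by points of $\mathcal N_\Delta$. Along a subsequence, the limits
\[
\eta_c=\lim\frac{-\log y_c}{\max_{c'}(-\log y_{c'})}
\]
exist. The vector $\eta$ is nonzero and supported on $O$. For an end $e$, let $e^-$ and $e^+$ be the gaps before and after it. If $e,\bar e$ are the ends of $\alpha$, then $e^+,\bar e^-$ lie on one side of $\alpha$ and $e^-,\bar e^+$ on the other. Equating the two expressions for $1-\kappa_\alpha^2$ in \eqref{eq:kappa} shows that
\[
\log y_{e^+}+\log y_{\bar e^-}-\log y_{e^-}-\log y_{\bar e^+}
\]
stays bounded. Hence
\[
\delta w_\alpha:=\eta_{e^+}-\eta_{e^-}=\eta_{\bar e^+}-\eta_{\bar e^-}
\]
is a well-defined variation of the weights. It is nonzero. Indeed, every boundary has a gap outside $O$, so $\eta$ cannot be constant on each boundary.

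On the words, $\delta w$ acts as $\sum_{c\in O}\eta_c(\partial_{w_e}-\partial_{w_{e+1}})$, where $c$ lies between $e$ and $e+1$. For $c\in O$ we have $q_e=q_{e+1}$ and $\kappa_e=\kappa_{e+1}=1$ throughout $\mathcal S$, by \eqref{eq:kappa}. Property (c) now shows that $\delta w\in\ker\partial_w\Phi^s$, and that $\sigma(\delta w,\cdot)$ vanishes on $T\mathcal S$.

It remains to check that $\delta w$ is tangent to $\mathcal S$. The projection of $\mathcal S$ to $(s,y)$ takes values in the frontier of $\Sigma_\Delta$, which has dimension at most $D$. The kernel of its differential therefore has dimension at least $D$. This kernel lies in $\ker\partial_w\Phi^s$, which has dimension $D$ by Lemma~\ref{lem:rank}. The two spaces coincide, so $\delta w\in T\mathcal S$.

Only the first case contributes, and the two values of $I(\mathbf p)$ are equal.
\end{proof}

\subsection{Flat and anti-de Sitter volumes}

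\begin{proof}[Proof of Theorems~\ref{thm:poly} and~\ref{thm:ads}]
The two strip maps
\[
\T(\bL)\times\mathcal W\to T\T|_{\T(\bL)},\qquad \T(\bL)\times\mathcal W\to\T\times\T(\bL)
\]
are continuous injections between connected oriented manifolds of the same dimension. The Jacobian of each therefore does not change sign over the union of the top cells. The constraints $a-a_i$ and $\cL-L_i'$ are pullbacks of submersions on the targets, so the same is true for the restrictions to the zero sets. Thus, in each geometry, the top power of the symplectic form has one sign on all the $Z_\Delta$. The lower cells have measure zero.

Corollary~\ref{cor:forms} and Proposition~\ref{prop:invariance} now show that both volumes equal $|I(\mathbf p)|$. Here $p_i=a_iL_i$ in the flat case and $p_i=\frac12(L_i'^2-L_i^2)$ in the anti-de Sitter case. Since $W_{g,n}>0$, the polynomial $I$ has no zero in $\R_{>0}^n$. We may thus take $F_{g,n}=\pm I$.

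Symmetry follows by relabeling the boundaries. By \eqref{eq:image}, the closure of $P_\Delta(\bL)$ is a Minkowski sum $\sum_iL_iP_i$ of rational polytopes. Its volume is therefore a polynomial in $\bL$ with non-negative rational coefficients. Theorem~\ref{thm:polytope} at $\ba=(1,\ldots,1)$ gives the same property for $F_{g,n}$.
\end{proof}

\section{Computation of the volumes}

By Theorem~\ref{thm:poly}, a single exponential moment in $\bL$ suffices to determine the polynomial:
\begin{equation}\label{eq:laplace}
\hat F_{g,n}(\boldsymbol\lambda)=\int W_{g,n}(\bL,\ba)\,e^{-\sum_iL_i-\sum_i\lambda_ia_i}\,\dd\bL\,\dd\ba .
\end{equation}
We first evaluate this moment on each cell, and then sum over all graphs.

\subsection{Cone volumes by inclusion--exclusion}

Let $\Gamma$ be the graph dual to $\Delta$, and let $\mathcal P_\Gamma=\bigcup_\bL P_\Delta(\bL)$. By \eqref{eq:image}, this cone is the image under $\psi$ of the positive orthant in $\R^{2E}$. On it, $\sum_iL_i=2\sum_\alpha\psi_\alpha$.

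\begin{lemma}\label{lem:cone}
We have
\[
4^{2g-2+n}\int_{\mathcal P_\Gamma}e^{-2\sum_\alpha\psi_\alpha}\,\dd\psi=\sum_C(-1)^{\#C}2^{E-|C|}.
\]
\end{lemma}
\begin{proof}
We express the left side as the degree of a variety and compute this degree with B\'ezout's theorem. Give each corner $c$ a complex variable $z_c$. For a half-edge $h$, let $z^h$ be the product of the variables of its two adjacent corners. Let $\mathcal V\subset\mathbb C^{2E}$ be the cone defined by the $E$ quadrics
\[
z^h=z^{\bar h},\qquad\text{one for each edge }\{h,\bar h\}.
\]
The exponent vector of $z^h/z^{\bar h}$ is the change in $y$ caused by adding $1$ to $t_h$ and $-1$ to $t_{\bar h}$. These $E$ vectors are therefore a basis of $\ker\psi$. Let $\mathsf K$ be the lattice they generate.

\emph{The part with no vanishing coordinate.} This part of $\mathcal V$ is a union of $[\ker\psi\cap\Z^{2E}:\mathsf K]$ translates of a torus with character lattice $\psi(\Z^{2E})$. By Kouchnirenko's theorem \cite[Theorem~4.16]{Stu}, the closure of each translate has degree equal to the normalized volume of the convex hull of the images of the unit vectors. Equivalently, it is the integral of $e^{-2\sum_\alpha\psi_\alpha}$ over $\mathcal P_\Gamma$, for the measure giving $\psi(\Z^{2E})$ covolume $1$.

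Multiplying by the index turns this measure into the quotient of $\dd y$ by the measure on $\ker\psi$ that gives $\mathsf K$ covolume $1$. The change of variables from $t$ to $y$ has determinant $2$ in each hexagon, so this quotient is $4^{2g-2+n}\dd\psi$. The total degree of this part is thus the left side of the lemma.

\emph{The other parts.} Consider a nonempty subset of $\mathcal V$ on which a given set $O$ of corners vanishes and no other. Let $\Gamma_O$ be the subgraph of edges whose equation reads $0=0$. A vertex with one corner in $O$ has degree $2$ in $\Gamma_O$, and a vertex with more has degree $3$. If there are $n_2$ and $n_3$ vertices of these kinds, then $\Gamma_O$ has $n_2+\frac32n_3$ edges and $|O|\geq n_2+2n_3$. The other equations involve only nonzero variables and have independent exponent vectors. The subset therefore has dimension
\[
2E-|O|-\bigl(E-n_2-\tfrac32n_3\bigr)\leq E-\tfrac12n_3 .
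\]
So the dimension is at most $E$, with equality exactly when $\Gamma_O$ is a loop configuration $C$ and $O$ consists of the $|C|$ corners between consecutive edges of $C$. Denote this subset by $\mathcal V_C$, and the degree of its closure by $d_C$.

\emph{B\'ezout's theorem.} Fix $C$. Impose the $|C|$ linear equations saying that its corners vanish, together with the quadrics of the $E-|C|$ other edges. The solution set lies in $\mathcal V$. It is thus a complete intersection of degree $2^{E-|C|}$, equal to the union of the closures of the $\mathcal V_{C'}$ with $C'\supseteq C$.

We claim that all multiplicities are $1$. On $\mathcal V_{C'}$, the quadrics of edges outside $C'$ have independent differentials in the nonzero variables. Along a cycle in $C'\setminus C$, the quadrics have the form
\[
z_jz_j^+=z_{j+1}z_{j+1}^-,
\]
where $z_j$ is the vanishing corner at the $j$th vertex and $z_j^\pm$ are the other two. Their differentials involve only the $\dd z_j$, with determinant $\pm(\prod_jz_j^+-\prod_jz_j^-)$. The rescaling $(z_1^+,z_1^-)\mapsto(xz_1^+,x^{-1}z_1^-)$ preserves each component of $\mathcal V_{C'}$, so this determinant is generically nonzero on each component. The full Jacobian thus has rank $E$ generically, which proves the claim.

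It follows that $2^{E-|C|}=\sum_{C'\supseteq C}d_{C'}$. Multiplying by $(-1)^{\#C}$ and summing over $C$ leaves $d_\emptyset$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Triangulations modulo $\Mod$ correspond to ribbon graphs, and their stabilizers to automorphism groups. Insert Theorem~\ref{thm:polytope} into \eqref{eq:laplace} and use \eqref{eq:mu} twice. The integral over $w$ gives the product over edges in \eqref{eq:graph}, and Lemma~\ref{lem:cone} gives the remaining factor. For $(g,n)=(0,3)$, the four graphs add up directly to $1/(\lambda_1\lambda_2\lambda_3)$.
\end{proof}

\subsection{The matrix integral}

\begin{proof}[Proof of Theorem~\ref{thm:kp}]
Let $\Lambda=\operatorname{diag}(\lambda_1,\ldots,\lambda_N)$ have distinct positive entries. For an integer $m\geq0$, consider Hermitian $N\times N$ matrices $Q,R_1,\ldots,R_m$ with the formal weight
\[
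\exp\frac1\hbar\tr\Bigl(-\frac12\Lambda Q^2+\frac13Q^3-\sum_{j=1}^m(\Lambda-Q)R_j^2\Bigr),
\]
normalized by its Gaussian part. The propagator is $2\hbar/(\lambda_i+\lambda_j)$ for $Q$ and $\hbar/(\lambda_i+\lambda_j)$ for each $R$. In Wick's expansion, the $R$-edges form a loop configuration with weight $m$ per cycle. A connected graph of type $(g,n)$ carries the factor $\hbar^{2g-2+n}$. Each coefficient in $\hbar$ is a polynomial in $m$, and by Theorem~\ref{thm:graph} the value of the expansion at $m=-1$ is $\mathcal Z$.

Let $l_1,\ldots,l_N$ be the eigenvalues of $H=\Lambda-Q$. Integrating out the $R_j$ produces the factor $\prod_{i,j}\bigl((l_i+l_j)/(\lambda_i+\lambda_j)\bigr)^{-m/2}$. The Gaussian integral over $Q$ is proportional to $\prod_{i,j}(\lambda_i+\lambda_j)^{-1/2}$, so at $m=-1$ the products over $\lambda_i+\lambda_j$ cancel. Moreover,
\[
\tr\Bigl(-\frac12\Lambda Q^2+\frac13Q^3\Bigr)=-\frac16\tr\bigl(Q^2(\Lambda+2H)\bigr)=\tr\Bigl(\frac12\Lambda H^2-\frac13H^3-\frac16\Lambda^3\Bigr).
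\]
For positive definite $H$, the middle expression is at most $-\frac16(\min_i\lambda_i)\tr Q^2$. By Laplace's method, $\mathcal Z$ is therefore the asymptotic expansion as $\hbar\downarrow0$ of the convergent integral
\[
c_N\,\hbar^{-N^2/2}\int_{H>0}\prod_{i,j}(l_i+l_j)^{1/2}\,\exp\frac1\hbar\tr\Bigl(\frac12\Lambda H^2-\frac13H^3-\frac16\Lambda^3\Bigr)\dd H ,
\]
where $c_N$ depends only on $N$.

Write $\mathsf V(x)=\prod_{i<j}(x_j-x_i)$. Diagonalizing $H$ gives the Jacobian $\mathsf V(l)^2$. By the Harish-Chandra--Itzykson--Zuber formula \cite{IZ}, the unitary average of $\exp(\tr(\Lambda H^2)/2\hbar)$ is proportional to
\[
\frac{\det\bigl(e^{\lambda_il_j^2/2\hbar}\bigr)}{\mathsf V(\lambda)\,\mathsf V(l_1^2,\ldots,l_N^2)} .
\]
The factors involving pairs of eigenvalues now simplify:
\[
\frac{\mathsf V(l)^2\prod_{i,j}(l_i+l_j)^{1/2}}{\mathsf V(l_1^2,\ldots,l_N^2)}=\mathsf V(l)\prod_i(2l_i)^{1/2}.
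\]
Andr\'eief's identity then turns the integral into a multiple of $\det(\phi_k(\lambda_j))/\mathsf V(\lambda)$, where
\[
\phi_k(\lambda)=\frac1{\sqrt{2\pi\hbar}}\int_0^\infty l^{k-1/2}\exp\Bigl(-\frac{(l-\lambda)^2(\lambda+2l)}{6\hbar}\Bigr)\dd l .
\]
Substituting $l=\lambda-x$ and taking Gaussian moments gives the series in the statement. The multiple is a constant times a power of $\hbar$. It equals $1$, because both sides of \eqref{eq:det} tend to $1$ as $\hbar\downarrow0$.

Finally, a series that has the form \eqref{eq:det} for all $N$, with $\phi_k=\lambda^{k-1}(1+O(\lambda^{-1}))$, is the KP tau function of the point of the Sato Grassmannian spanned by the $\phi_k$; see \cite[Section~4]{Kon}.
\end{proof}

\end{document}
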